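# A gauge-free Beale–Kato–Majda criterion for the Einstein vacuum equations in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth vacuum spacetime of any dimension does not break down as long as some timelike vector field has deformation tensor in $L^1_tL^\infty_x$. No gauge condition is imposed, and the hypothesis is needed only in the past of the putative singularity. It follows that first singularities never admit Lipschitz extensions. We also show that a CMC foliation in dimension $3+1$ continues as long as its second fundamental form is bounded, which answers a question of Klainerman and Rodnianski.

## 1. Introduction

Let $(M,g)$ be a smooth time-oriented Lorentzian manifold of dimension $n+1\ge4$ with $\mathrm{Ric}=\lambda g$, where $\lambda$ is constant. Write $D$ for its connection and $R$ for its Riemann tensor. A future timelike vector field $X$ defines a Riemannian metric and a deformation tensor,
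$$\hat g=g-2\,X^\flat\otimes X^\flat/g(X,X),\qquad \pi=\mathcal L_Xg .$$

### Previous results

All of the following concern dimension $3+1$. We write $k$ and $N$ for the second fundamental form and lapse of a foliation.

* Anderson [A] proved that a constant mean curvature (CMC) foliation continues while $|R|$ is bounded.
* Klainerman and Rodnianski [KR] proved that a CMC or maximal foliation continues while $|k|+|\nabla\log N|$ is bounded. This quantity is comparable to $|\pi|$ for the unit normal. They proposed two refinements: an integral condition in time, and the removal of $\nabla\log N$. See [Sh] for matter fields and [VM] for another approach.
* Parlongue [P1] obtained an $L^2_tL^\infty_x$ criterion for maximal foliations. Wang [W] obtained the scale-invariant $L^1_tL^\infty_x$ criterion for CMC foliations. Parlongue [P2] gave a local version for the unit normal of a harmonic time function.
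* The bounded $L^2$ curvature theorem [KRS] gives a different criterion, at the level of curvature, for maximal foliations.
* Chen [C] allowed an arbitrary $X$. He showed that bounded $\pi$ gives interior $W^{1,p}$ bounds for $g$. This does not bound curvature, and his statement is false in higher dimensions.

### New results

A *past region* is an open set $\Omega\subset M$, together with a smooth function $t$ and a smooth future timelike field $X$ defined near $\overline\Omega$, such that the following hold for some finite $T$ and $B$.

**(H1)** On $\Omega$ we have $0<t<T$. For each $T'<T$ the set $\Omega\cap\{t\le T'\}$ is relatively compact in $M$. Past-directed causal curves starting in $\Omega$ stay in $\Omega$ until they reach $t=0$.

**(H2)** On $\Omega$ we have $B^{-1}\le|X|_{\hat g}\le B$, and $B^{-1}|v|_{\hat g}\le dt(v)\le B|v|_{\hat g}$ for all future causal $v$.

For example, $\Omega$ may be a slab with compact slices, or just the past of one ideal point. No bound is assumed on the second fundamental form of the slices or on the antisymmetric part of $DX$.

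**Theorem 1.** *Let $\Omega$ be a past region with*
$$\int_0^T\ \sup_{\Omega\cap\{t=s\}}|\mathcal L_Xg|_{\hat g}\ ds<\infty. \tag{1}$$
*Then $\sup_\Omega|D^jR|_{\hat g}<\infty$ for every $j\ge0$.*

**Theorem 2.** *If in addition $M$ is a maximal globally hyperbolic development, then every future-directed timelike curve in $\Omega$ has a future endpoint in $M$.*

**Corollary 3.** *Let the maximal development $M$ of smooth vacuum data on $\Sigma$ be an open subset of a spacetime $\tilde M$ with locally Lipschitz metric. Then no $p\in\tilde M\setminus M$ has a neighbourhood $U$ with $J^-(p,U)\setminus\{p\}\subset M$. In particular, if $\tilde M$ is globally hyperbolic with Cauchy hypersurface $\Sigma$, then $\tilde M=M$.*

The extension $\tilde M$ need not satisfy any field equation.

**Theorem 4.** *Let $n=3$ and $\lambda=0$. Consider a foliation by compact Cauchy hypersurfaces with $\operatorname{tr}k=t\in[t_0,t_*)$, where $t_*<0$. If $|k|$ is bounded, then the spacetime and the foliation extend beyond $t_*$.*

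Combined with [A] and the lapse bounds of [W, §3], Theorem 1 contains the CMC criteria of [KR] and [W]. In harmonic time with zero shift, the choice $X=\partial_t$ shows that $\int\|Nk\|_\infty\,dt<\infty$ alone suffices. The time exponent in (1) is sharp, since Kasner singularities have $|\pi|=c/(T-t)$.

Only Theorem 4 uses the results of [C]. We do not decide whether $\int\|k\|_\infty\,dt<\infty$ alone suffices in CMC gauge.

### Method

We start from the observation underlying [C]: the Einstein equations become elliptic once $\mathcal L_Xg$ is controlled. We turn it into a pointwise inequality, roughly $|R|^2\lesssim|\pi|\,|DR|$, with maximal functions over past cones on the right. Interpolation along timelike geodesics then makes a high-order energy estimate linear, up to one logarithm. The logarithm is absorbed as in [BKM]. No parametrix or null geometry is needed.

## 2. Reduction to a local estimate

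Fix an integer $m\ge4n$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $n,m,B$. The number $\delta>0$ is small in terms of these, and **no constant depends on $\delta$**.

We use coordinates $y=(y^0,\vec y)$ on $\mathbb R^{1+n}$, Euclidean norms $|\cdot|$, and the Minkowski metric $\eta$. The *speed* of a vector $v$ is $|\vec v|/|v^0|$.

Let $\mathcal D\subset\mathbb R^{1+n}$ be open with diameter $\lesssim1$. Let $g$ and $t$ be smooth near $\overline{\mathcal D}$, with $\mathrm{Ric}=\lambda g$, and let $X=\partial_0$. Assume the following on $\mathcal D$.

**(L1)** $|g-\eta|\le\delta$ and $|\pi|\le a(t)$, where $\int_{\mathbb R}a\le\delta$.

**(L2)** $-1<t<1$, and $B^{-1}|v|\le dt(v)\le B|v|$ for future causal $v$. Past-directed causal curves stay in $\mathcal D$ until $t=-1$. Lines parallel to $X$ meet $\mathcal D$ in intervals.

**(L3)** $|D^jR|\le K$ on $\{t\le0\}$ for $j\le m$, where $K\ge1$.

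**Proposition 5.** *Under these assumptions, $|D^jR|\le CK^C$ on $\mathcal D$ for $j\le m-n-1$.*

**Proof of Theorem 1 from Proposition 5.** Choose $t_0<T$ so that the part of (1) over $[t_0,T)$ is much smaller than $\delta$. Near each point $z$ of the compact set $\overline\Omega\cap\{t=t_0\}$, choose coordinates with $\partial_0=X/|X(z)|_{\hat g}$ and $g(z)=\eta$. Extend them along the flow of $X$. We call these *flow charts*.

In a flow chart, $\partial_0g_{\mu\nu}=\pi_{\mu\nu}/|X(z)|_{\hat g}$. Backward flow lines stay in $\Omega$. So if the initial neighbourhood is small, (L1) holds on the part of $\Omega\cap\{t\ge t_0\}$ in the chart. Finitely many flow charts suffice.

Let $\tau$ be small and let $p\in\Omega$ have $t(p)>T-\tau$. Let $\mathcal D_p$ be the chronological past of $p$ within $\Omega\cap\{t>T-2\tau\}$. By (H2), its projection along $X$ to $\{t=t_0\}$ has diameter $O(\tau)$. Hence, for a $\tau$ independent of $p$, its compact closure lies in one flow chart.

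Rescale lengths by $\tau^{-1}$ and translate $t$. Then (L1)–(L3) hold on $\mathcal D_p$, with $2B$ in place of $B$ and with $K$ independent of $p$. Since $m$ is arbitrary, Theorem 1 follows. ∎

### Norms and maximal functions

By (L2), $(t,\vec y)$ are coordinates on $\mathcal D$, with Jacobian comparable to $1$. We extend functions by zero and write $\|f\|_{s,q}$ for the $L^s_tL^q_{\vec y}$ norm. With $M_{\vec y}$ the spatial Hardy–Littlewood operator, put
$$\mathcal Mf(t,\vec y)=\sup_{h>0}\frac1h\int_{t-h}^t\big(M_{\vec y}|f|^{4n}\big)^{1/(4n)}(t',\vec y)\,dt' .$$
The maximal operator $M_t$ in $t$ is bounded on $L^s(\mathbb R;L^q)$ for $1<s,q<\infty$, over any $\sigma$-finite measure space [FS]. Hence
$$\|\mathcal Mf\|_{s,q}\le C_{s,q}\|f\|_{s,q}\qquad(1<s<\infty,\ \ 4n<q<\infty). \tag{2}$$

### Geodesics

Let $\varrho$ denote the hyperbolic distance between future timelike directions at a point.

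**Lemma 6.** (i) *Along a timelike geodesic in $\mathcal D$ with unit tangent $V$, $\cosh\varrho(V,X)$ varies by a factor $1+O(\delta)$. If $\varrho(V,X)\lesssim1$, parallel transport along it is bounded, and $g(X,V)$ varies by $O(\int a\,dt)$, the integral being taken over its time interval.*

(ii) *If a segment $[w,z]\subset\mathcal D$ has speed at most $1/3$, its endpoints are joined by a geodesic in $\mathcal D$ of speed at most $2/5$.*

*Proof.* We have $|\frac d{ds}g(X,V)|=\frac12|\pi(V,V)|\lesssim a\,|g(X,V)|\,dt(V)$. An orthonormal frame whose timelike vector is at bounded distance from $X$ is bounded. This gives (i).

By (L2) and the limit curve theorem, $\mathcal D$ is globally hyperbolic. The Avez–Seifert theorem gives a maximizing geodesic between $w$ and $z$. Comparing its length with that of the segment shows that $V^0\le3/\sqrt8+O(\delta)$ somewhere on it. By (i) this holds everywhere on it, which gives (ii). ∎

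## 3. Frames on past cones

Define
$$C_r(p)=\{p+v:\ -r\le v^0\le0,\ |\vec v|\le|v^0|/2\},\qquad \kappa(C_r(p))=r^{3/4}\|R\,1_{C_r(p)}\|_{1,4n}.$$
All cones considered lie in $\mathcal D$. Both $\kappa$ and $\int a\,dt$ are invariant under the rescaling $(y,t,g,X)\mapsto(y/r,\,t/r,\,g/r^2,\,rX)$.

Let $\Pi$ denote parallel transport along straight rays from the vertex $p$. Call the cone *$b$-tame* if $\varrho(\Pi X(p),X(z))\le b$ at each of its points $z$.

Fix an orthonormal frame at $p$ with $e_0$ proportional to $X$. A *frame* on the cone means a smooth orthonormal extension $e_a$ of it. Its coframe is $\theta^a$ and its connection form is $\omega$. Put
$$[\omega]=\sup_\gamma\Big(r\int_\gamma|\omega|^2\,|dy^0|\Big)^{1/2},$$
where $\gamma$ ranges over curves of speed at most $1/2$ in the cone.

If $[\omega]\le1$, parallel transport along such a curve has matrix $I+O([\omega])$ in the frame. In particular, the frame differs from the radially parallel frame by a matrix $I+O([\omega])$. On a $40$-tame cone it is therefore bounded, and so is its coframe.

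The next lemma adapts Uhlenbeck's continuity method [U].

**Lemma 7.** *There is $\varepsilon_0>0$ with the following property. If $C_r(p)$ is $40$-tame and $\kappa(C_r(p))\le\beta$ with $0<\beta\le\varepsilon_0$, then the cone carries a frame and smooth functions $x^a$ such that*
$$[\omega]\lesssim\beta,\qquad x(p)=0,\qquad|\theta^a-dx^a|\lesssim\beta .$$

*Proof.* Rescale so that $r=1$, and write $C=C_1(p)$. Let $H$ be the Poincaré homotopy operator on $C$, averaged smoothly over base points [IL]. It preserves smoothness. On forms $\phi$ of positive degree,
$$\phi=dH\phi+Hd\phi,\qquad|H\phi|\lesssim\mathcal I|\phi|,\qquad \mathcal If(y):=\int_C\frac{f(z)\,dz}{|y-z|^n}.$$
Let $\|f\|_{(j)}$ be the supremum of the $L^j(dy^0)$ norms of $f$ along curves of speed at most $1/2$ in $C$. We claim that
$$\|\mathcal If\|_\infty\lesssim\|f\|_{(2)},\qquad\|\mathcal If\|_{(2)}\lesssim\|f\|_{(1)},\qquad\|\mathcal If\|_{(2)}\lesssim\|f\|_{1,4n}. \tag{3}$$

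Extend such a curve $(s,\vec\gamma(s))$ to all $s$, and substitute $z=(s',\vec\gamma(s')+h)$. Each translate of the curve meets $C$ in an arc. The kernel is $O((|s-s'|+|h|)^{-n})$. Its $L^2(ds)$ norm is $O(|h|^{1/2-n})$, which is locally integrable in $h\in\mathbb R^n$. The inequalities of Minkowski and Young give the first two bounds.

For the third, use $|y-z|\gtrsim|t(y)-t(z)|+|\vec y-\vec z|$ and Hölder's inequality to get
$$|\mathcal If(y)|\lesssim\int|t(y)-t'|^{-1/4}\|f(t')\|_{L^{4n}}\,dt' .$$
This kernel is locally square integrable, which proves (3).

*Improving a frame.* Choose $\epsilon\in(0,1)$ with $\epsilon\sup_C|R|\le\beta$. Set $\|\omega\|_*=[\omega]+\epsilon\sup|\omega|$. Suppose a frame has $b:=\|\omega\|_*\le1$. The frame is bounded, so $\mathcal R=d\omega+\omega\wedge\omega$ satisfies $|\mathcal R|\lesssim|R|$. Put
$$\xi=H\omega-H\omega(p),\qquad\zeta=\omega-d\xi=H\mathcal R-H(\omega\wedge\omega).$$
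By (3), $|\xi|\lesssim b$ and $\|\zeta\|_*\lesssim\beta+b^2$. Change the frame by the Lorentz matrix $e^{-\xi}$. The new connection form $\omega'=e^\xi\omega e^{-\xi}+e^\xi d(e^{-\xi})$ satisfies $|\omega'|\lesssim|\zeta|+b|\omega|$. Thus
$$\|\omega'\|_*\le C_1(\beta+b^2).$$

*Continuity.* For $0<\sigma\le1$, let $b(\sigma)$ be the infimum of $\|\omega\|_*$ over frames on $C_\sigma(p)$, computed after rescaling that cone to unit size. The previous step shows that $b(\sigma)<1$ implies $b(\sigma)\le C_1(\beta+b(\sigma)^2)$. By smoothness, $b(\sigma)\to0$ as $\sigma\to0$.

A frame on $C_\sigma(p)$ gives one on $C_{\sigma'}(p)$ by radial parallel transport from $p+v$ to $p+(\sigma'/\sigma)v$. After pulling back by this dilation, the connection form changes by an integral of curvature over the short connecting segments. Since $R$ is bounded on $C$, we get $b(\sigma')\le b(\sigma)+o(1)$ as $\sigma'/\sigma\to1$, uniformly while $b(\sigma)<1$. Increasing $\sigma$ in small steps gives $b(1)\le2C_1\beta$.

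Finally put $x^a=H\theta^a-H\theta^a(p)$. Then $\theta^a-dx^a=-H(\omega^a{}_b\wedge\theta^b)=O(\beta)$ by (3). ∎

Tameness compensates for the noncompactness of the Lorentz group. It holds automatically when $\kappa$ is small.

**Lemma 8.** *There is $\varepsilon_1>0$ such that $\kappa(C_{8r}(p))\le\varepsilon_1$ implies that $C_r(p)$ is $5$-tame.*

*Proof.* We first show that if $C_s(q)$ is $40$-tame and $\kappa(C_s(q))\le\varepsilon_1$, then $C_{s/4}(q)$ is $5$-tame.

Let $z\in C_{s/4}(q)$ and $w=q-s\partial_0$. By Lemma 6, $w$ is joined to $q$ and to $z$ by geodesics of speed at most $2/5$. These lie in $C_s(q)$, and their tangents stay within distance $1$ of $X$. So transport along the broken geodesic carries $X(q)$ to within distance $4$ of $X(z)$. In the frame of Lemma 7, both this transport and $\Pi$ are $I+O(\varepsilon_1)$. This proves the assertion.

Now consider the following statement: $C_\rho(q)$ is $5$-tame for every $q\in C_{8r-8\rho}(p)$. By smoothness it holds for small $\rho$. Suppose it holds for some $\rho\le r/2$, and let $q\in C_{8r-16\rho}(p)$. Cutting rays into eight pieces shows that $C_{8\rho}(q)$ is $40$-tame. Hence $C_{2\rho}(q)$ is $5$-tame, and the statement holds for $2\rho$. By induction it holds for $\rho=r$. ∎

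## 4. The pointwise curvature estimate

Fix $p\in\mathcal D$ with $t(p)\ge0$, and set
$$\mu=1+\mathcal MR(p),\qquad\alpha(r)=\int_{t(p)-2Br}^{t(p)}a,\qquad A_\ell(t)=\sup_{s\ge\ell}\frac1s\int_{t-s}^ta .$$
If $\mu r^2\le\delta^{1/4}$, then $C_{8r}(p)\subset\mathcal D$ and $\kappa(C_{8r}(p))\lesssim\mu r^2$. Lemmas 7 and 8 then provide a frame and functions $x^a$ on $C_r(p)$ with errors $O(\mu r^2)$. We call them the *gauge of scale $r$*.

**Lemma 9.** *If $4r\le s$ and $\mu s^2\le\delta^{1/4}$, then on $C_r(p)$*
$$|X-\Pi X(p)|\lesssim r/s+\alpha(s)+\mu s^2 .$$

*Proof.* Call the right side $e$. Use the gauge of scale $s$, and identify vectors with their frame components.

Let $V$ be a future unit vector at $p$ of speed at most $1/20$. Follow its geodesic back to a point $w$ with $w^0=p^0-s$. By Lemma 6 its speed stays below $1/10$. For $z\in C_r(p)$ the segment $[w,z]$ then has speed at most $3/10$. So there is a geodesic from $w$ to $z$ in $C_s(p)$. Let $V'$ be its unit tangent at $z$.

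The frame components of both tangents are constant up to $O(\mu s^2)$. If $\tau,\tau'\approx s$ are the lengths of the two geodesics, then
$$x(p)-x(w)=\tau V+O(\mu s^3),\qquad x(z)-x(w)=\tau'V'+O(\mu s^3).$$
Since $|x(z)-x(p)|\lesssim r$ and both vectors are unit, $V'=V+O(e)$. By Lemma 6(i), the five numbers
$$\eta(X(z),V),\quad\eta(X(z),V'),\quad\eta(X(w),V'),\quad\eta(X(w),V),\quad\eta(X(p),V)$$
agree up to $O(e)$. As $V$ ranges over a fixed open set of unit vectors, the lemma follows. ∎

**Proposition 10.** *For every $\ell>0$,*
$$|R(p)|\lesssim\delta^{1/4}\mu+\ell^{-1}A_\ell(t(p))+\ell\,\mathcal M(DR)(p). \tag{4}$$

*Proof.* Define $r_1$ by $\mu r_1^2=\delta^{3/4}$. For $r\le r_1$ write $\beta=\mu r^2$. We construct averages $\langle R\rangle_r$ of the frame components of $R$ such that
$$|\langle R\rangle_r-\langle R\rangle_{r/2}|\lesssim r^{-1}A_r(t(p))+\mu\beta^{1/3}, \tag{5}$$
$$|\langle R\rangle_r|\lesssim r^{-2}\delta+\mu\beta^{1/3}, \tag{6}$$
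$$|R(p)-\langle R\rangle_r|\lesssim r\,\mathcal M(DR)(p)+\mu\beta. \tag{7}$$
These imply (4). If $\ell\ge r_1$, use (6) and (7) at $r_1$. Otherwise choose $r=2^{-j}r_1\in[\ell,2\ell)$. Then use (7) at $r$ and (6) at $r_1$, and sum (5) over the intermediate scales.

**Step 1: the averages.** Use the gauge of scale $r$. Apply Lemma 9 with $s=r\beta^{-1/3}$, for which $\mu s^2=\beta^{1/3}\le\delta^{1/4}$. It gives
$$X=u\,e_0+Z,\qquad|Z|\lesssim\chi:=\beta^{1/3}+\alpha(s)\lesssim\delta^{1/4},$$
where $u=1+O(\delta)$ is constant.

Rescale the cone to unit size. Let
$$\mathcal K=\{-\tfrac12<x^0<0,\ |\vec x|<|x^0|/4\}.$$
The map $x$ is a local diffeomorphism with $\partial/\partial x^a=e_a+O(\beta)$, and $e_0$ is close to $X$. Hence rays in $\mathcal K$ lift to curves from $p$ of speed less than $1/2$. These lifts define an embedding $\Psi:\mathcal K\to C_1(p)$ with $x\circ\Psi=\mathrm{id}$. We use $x$ as coordinates on its image.

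Fix $\varphi=\varphi_0(x^0)\varphi_1(\vec x)\ge0$, smooth and supported within distance $1/100$ of $(-\frac14,0)$. Take $\varphi_1$ radial and both factors of integral one. Define
$$\langle R\rangle_r=r^{-2}\int\varphi\,R_{abcd}\,dx,$$
where $R_{abcd}$ are the frame components of the rescaled curvature.

**Step 2: linearization.** Write $f=O_w(e)$ if the pairing of $f$ with each fixed test function on $\mathcal K$ is $O(e)$. Write $f\equiv f'$ if $f-f'=O_w(\beta^2)$. These relations may be differentiated.

Put $\theta_a=(\eta_{ac}+h_{ac}+j_{ac})\,dx^c$, with $h$ symmetric and $j$ antisymmetric. Put $\omega_{ab}=\omega_{abc}\,dx^c$. We know that
$$\|h\|_\infty+\|j\|_\infty+\|\omega\|_{L^2}+\|R\|_{L^1}\lesssim\beta .$$
So the quadratic terms in Cartan's structure equations are $O(\beta^2)$ in $L^1$. Those equations give
$$\omega_{abc}\equiv\partial_bh_{ac}-\partial_ah_{bc}-\partial_cj_{ab},\qquad R_{abcd}\equiv\partial_c\omega_{abd}-\partial_d\omega_{abc}. \tag{8}$$
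Define
$$(Lh)_{abcd}=\partial_b\partial_ch_{ad}+\partial_a\partial_dh_{bc}-\partial_a\partial_ch_{bd}-\partial_b\partial_dh_{ac}.$$
With $g$ expressed in the coordinates $x$, it follows that
$$R\equiv Lh\equiv\tfrac12Lg . \tag{9}$$

The operator $L$ annihilates constants and symmetrized gradients. The tensor $Lh$ satisfies the flat Bianchi identities. By (9) and the Einstein equations, its Ricci contraction is $\equiv$ a constant. The contracted Bianchi identity gives $\partial^aR_{abcd}\equiv0$. The divergence of the uncontracted identity then gives
$$\Box_\eta R_{abcd}\equiv0. \tag{10}$$

**Step 3: proof of (5).** We have
$$g(D_{e_c}X,e_a)=u\,\omega_{a0}(e_c)+e_c(Z_a)+\omega_{ab}(e_c)Z^b .$$
Symmetrize in $a,c$ and integrate against a test function, using the volume form $dv_g=(1+O(\beta))\,dx$. Integrate $e_c(Z_a)$ by parts, noting that $\operatorname{div}e_c=O(|\omega|)$. Using (8) and $\|\pi\|_{L^1}\lesssim\alpha(r)$, we obtain
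$$2u\,\partial_0h_{ac}+\partial_aY_c+\partial_cY_a=O_w(\alpha(r)+\beta\chi),\qquad Y_a=Z_a-u(h_{a0}+j_{a0}).$$
Apply $L$, and then use (9) and (10). With $\Delta$ the spatial Laplacian,
$$\partial_0R_{abcd}=O_w(\alpha(r)+\beta\chi),\qquad\Delta R_{abcd}=O_w(\alpha(r)+\beta\chi).$$

Let $\varphi^\sharp(x)=2^{n+1}\varphi(2x)$. A radial test function with integral zero is the Laplacian of a test function supported in the same ball. Changing one factor of $\varphi$ at a time, we can therefore write $\varphi-\varphi^\sharp=\partial_0\psi_0+\Delta\psi_1$ with $\psi_0,\psi_1\in C_c^\infty(\mathcal K)$. Hence
$$\int(\varphi-\varphi^\sharp)R_{abcd}\,dx=O(\alpha(r)+\beta\chi).$$

Next compare with the gauge $(e',x',\Psi')$ of scale $r/2$. Both frames are within $O(\beta)$ of the radially parallel frame, so $dx-dx'=O(\beta)$. Thus $\Theta=x\circ\Psi'$ satisfies $d\Theta=I+O(\beta)$ and $\Theta(v)=v+O(\beta|v|)$. By uniqueness of lifts, $\Psi\circ\Theta=\Psi'$ on a slightly smaller cone than $\mathcal K/2$. That cone contains a fixed neighbourhood of $\operatorname{supp}\varphi^\sharp$. Changing variables and using $\|R\|_{L^1}\lesssim\beta$ gives
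$$\int\varphi^\sharp R_{abcd}\,dx=r^2\langle R\rangle_{r/2}+O(\beta^2).$$
Finally, $\alpha(r)+\beta\alpha(s)\lesssim(r+\beta s)A_r\lesssim rA_r$. This proves (5).

**Step 4: proof of (6).** Put $\chi'=\beta^{1/3}+\delta$. Since $e_0=X+O(\chi')$ and $g=\eta+O(\delta)$ in the coordinates $y$, the matrix $d\Psi$ is everywhere within $O(\chi')$ of the orthogonal group.

Work on a fixed ball in $\mathcal K$ containing $\operatorname{supp}\varphi$. John's rigidity theorem [J] gives a single orthogonal matrix $P$ with $\|d\Psi-P\|_{L^4}\lesssim\chi'$.

For any constant matrix $P$, put $\zeta=\Psi-Px$ and $\xi_a=\eta(P\partial_a,\zeta)$. By (L1),
$$g_{ab}=\eta(P\partial_a,P\partial_b)+\partial_a\xi_b+\partial_b\xi_a+\eta(\partial_a\zeta,\partial_b\zeta)+O(\delta). \tag{11}$$
Use this first with John's matrix. Since $g_{ab}=\eta_{ab}+O(\beta)$, the symmetrized gradient of $\xi$ is within $O(\beta+\delta+\chi'^2)$ of a constant in $L^2$. By Korn's inequality the same holds for $d\xi$, and hence for $d\Psi$. So there is a constant matrix $P'$ with
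$$\|d\Psi-P'\|_{L^2}\lesssim\beta^{2/3}+\delta .$$
Now use (11) with $P'$ and apply $L$. The first three terms disappear, leaving $Lg=O_w(\beta^{4/3}+\delta)$. By (9) this proves (6).

**Step 5: proof of (7).** Return to the original scale. Radial transport gives, for $z\in C_r(p)$,
$$|R_{abcd}(z)-R_{abcd}(p)|\lesssim r\int_0^1|DR|(p+\sigma(z-p))\,d\sigma+\beta|R(z)| .$$
Average in $z$. The mean of $|f|$ over any cone with vertex $p$ is $O(\mathcal Mf(p))$, so (7) follows. ∎

Now put
$$Q=2+\sup_{\mathcal D}|DR|,\qquad A=A_{1/Q},\qquad\Lambda=1+\|A\|_{L^1(-1,1)} .$$
The number $Q$ is finite by smoothness. Bounding the supremum in $A$ by a sum over dyadic scales gives
$$\Lambda\lesssim1+\delta\log Q. \tag{12}$$
Optimize (4) over $\ell\ge1/Q$, using $\mathcal M(DR)\le Q$. Together with (L3), this gives on all of $\mathcal D$
$$|R|\lesssim K+\delta^{1/4}\mathcal MR+\big(A\,\mathcal M(DR)\big)^{1/2}. \tag{13}$$

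## 5. Interpolation along geodesics

For $0\le i\le m$ define, on $\mathcal D$,
$$U_i=K+\sum_{j\le i}|D^jR|,\qquad W(t)=K^{m+1}+\sup_{t'\le t}\|U_m(t')\|_{L^2}.$$
Set
$$\vartheta_i=\frac{i+1}{m+1},\qquad s_i=\frac1{1-\vartheta_i},\qquad q_i=\frac2{\vartheta_i},\qquad u_i=W^{-\vartheta_i}U_i,\qquad N_i=\|u_i\|_{s_i,q_i}.$$
All $N_i$ are finite, and $N_m\le1$.

**Lemma 11.** *We have $N_i\lesssim\Lambda^{1-\vartheta_i}$.*

*Proof.* The function $W$ is nondecreasing and $\mathcal M$ involves only the past. So negative powers of $W$ may be moved inside $\mathcal M$. Since $\vartheta_1=2\vartheta_0$, (13) gives
$$u_0\lesssim1+\delta^{1/4}\mathcal Mu_0+(A\,\mathcal Mu_1)^{1/2}.$$
Apply Hölder's inequality and (2), noting that $q_1=m+1>4n$. Absorbing the middle term gives
$$N_0\lesssim1+(\Lambda N_1)^{1/2}. \tag{14}$$

We claim that
$$N_i^2\lesssim N_{i-1}N_{i+1}\qquad(1\le i\le m-1). \tag{15}$$
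Given this, convexity yields $N_i\lesssim N_0^{1-i/m}$. Then (14) gives $N_0\lesssim\Lambda^{m/(m+1)}$, and the lemma follows.

To prove (15), let $\mathcal G$ be the set of unit-speed timelike geodesics with $\varrho(V,X)\le2$ at $t=-1/2$. Follow each for as long as it stays in $\mathcal D$. Give $\mathcal G$ the Liouville flux measure, which the geodesic flow preserves from slice to slice.

By Lemma 6 and (L2), the tangents of these geodesics over any later slice include all $V$ with $\varrho(V,X)\le1$. They all satisfy $\varrho(V,X)\le3$. On this set the flux measure is comparable to $d\vec y\,dV$. Thus, for functions $f$ and tensors $F$, on each such slice
$$\|f\|_{L^q(\mathcal G)}\approx\|f\|_{L^q_{\vec y}},\qquad\|D_VF\|_{L^q(\mathcal G)}\approx\|DF\|_{L^q_{\vec y}}. \tag{16}$$

Take $F=D^{i-1}R$ and a point with $t\ge0$ on one of these geodesics. Apply Taylor's formula in a parallel frame, which is bounded by Lemma 6. For some fixed $c>0$ and all $0<h\le c$,
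$$|D_VF|\lesssim h^{-1}\operatorname{avg}_hU_{i-1}+h\operatorname{avg}_hU_{i+1},$$
where the averages are over the preceding proper time $h$.

The first term tends to infinity as $h\to0$. Choose $h$ so that the two terms are equal. If there is no such $h$, take $h=c$ and use $U_{i-1}\le U_{i+1}$. In either case, since $W$ is nondecreasing,
$$W^{-2\vartheta_i}|D_VF|^2\lesssim(\operatorname{avg}_hu_{i-1})(\operatorname{avg}_hu_{i+1}). \tag{17}$$

Proper time is comparable to $t$. Let $M_t$ be the uncentred maximal operator in $t$ along each geodesic.

If $i<m-1$, bound (17) by $M_tu_{i-1}\cdot M_tu_{i+1}$. Then apply Hölder's inequality and [FS].

If $i=m-1$, then $s_{i+1}=\infty$ and [FS] does not apply to the second factor. However, $\operatorname{avg}_hu_{i-1}\lesssim M_tu_{i-1}$ throughout the interval of averaging. So (17) is also bounded by
$$M_t\big(u_m\,M_tu_{m-2}\big).$$
The exponents $s_i/2=(m+1)/2$ and $q_i/2=(m+1)/m$ lie in $(1,\infty)$. Hence [FS] applies to both maximal operators here.

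In both cases (16) gives the required bound for $D^iR$ on $\{t\ge0\}$. By (L3), the rest of $u_i$ is $O((u_{i-1}u_{i+1})^{1/2})$ pointwise. This proves (15). ∎

## 6. The energy estimate and the proof of Proposition 5

We need energies that involve only the symmetric part of $DX$. We use Senovilla's superenergy tensors [Se]. For $p$-forms $\phi,\phi'$ put
$$\mathsf T_{Y,Y'}(\phi,\phi')=\langle i_Y\phi,i_{Y'}\phi'\rangle+\langle i_{Y'}\phi,i_Y\phi'\rangle-g(Y,Y')\langle\phi,\phi'\rangle .$$
This is the polarized stress-energy tensor of a $p$-form. As a bilinear form in $\phi,\phi'$, it is positive semidefinite for future causal $Y,Y'$ and positive definite for future timelike $Y,Y'$. Its divergence contains derivatives of $\phi,\phi'$ only through their exterior derivatives and divergences.

Regard $F=D^jR$ as a section of $(\Lambda^1)^{\otimes j}\otimes\Lambda^2\otimes\Lambda^2$. Take the tensor product of the forms $\mathsf T$ over these $j+2$ factors and evaluate it on $(F,F)$. Symmetrize in the $2j+4$ vector arguments, and call the result $S_j$. Define $J_j$ by
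$$g(J_j,\cdot)=-S_j(\cdot,X,\dots,X).$$

Tensor products preserve positivity. Hence $J_j$ is future causal or zero, and its flux density through the slices of $t$ is comparable to $|D^jR|^2$. Because $S_j$ is totally symmetric,
$$|\operatorname{div}J_j|\lesssim|\operatorname{div}S_j|+|\pi|\,|D^jR|^2 .$$

For $j<m$ we simply use $|\operatorname{div}S_j|\lesssim U_m^2$.

For $j=m$, the divergence of $S_m$ is bilinear in $F$ and in the exterior derivatives and divergences of $F$ in its separate factors. Commute derivatives, and use the Bianchi identity, $\operatorname{div}R=0$ and $\Box R=R*R$. Each of these exterior derivatives and divergences becomes a sum of terms $D^iR*D^lR$ with $i+l=m-1$. Consequently $J=\sum_{j\le m}J_j$ satisfies
$$|\operatorname{div}J|\lesssim(1+a)U_m^2+U_m\sum_{i+l=m-1}U_iU_l .$$

Flow a slice of $\mathcal D$ backward to $t=0$ along the timelike field $J+\epsilon X$. The resulting tube stays in $\mathcal D$. Apply the divergence theorem on it and let $\epsilon\to0$. This requires no regularity of $\partial\mathcal D$. Since $\vartheta_i+\vartheta_l=1$ when $i+l=m-1$, we obtain
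$$W(t)^2\lesssim K^{2m+2}+\int_0^t\Big(1+a+\sum_{i+l=m-1}\|u_i\|_{L^{q_i}}\|u_l\|_{L^{q_l}}\Big)W^2\,dt' .$$
By Hölder's inequality and Lemma 11, the bracket has time integral $O(\Lambda)$. Grönwall's inequality and (12) give
$$\sup W\lesssim K^{m+1}Q^{C\delta}. \tag{18}$$

It remains to bound $Q$. By (12), (18) and Lemma 11, $\|R\|_{1,4n}\lesssim K^CQ^{C\delta}$. By Lemma 8 there is therefore an $r\le1$ with
$$r^{-1}\lesssim K^CQ^{C\delta}$$
such that $C_r(p)$ is $5$-tame whenever $t(p)\ge0$.

On such a cone every tensor $F$ satisfies $|F(p)|\lesssim|F(z)|+\int_{[z,p]}|DF|$. Average over $z$ and use (L3). For $i<m$ and every $p\in\mathcal D$, this gives
$$U_i(p)\lesssim K+r^{-1}\int_{\mathcal D}\frac{U_{i+1}(z)}{|p-z|^n}\,dz .$$
Starting from $U_m\in L^2(\mathcal D)$, apply Young's inequality $n+1$ times, lowering the reciprocal exponent by $1/(2n+2)$ each time. The result is
$$\sup U_{m-n-1}\lesssim r^{-n-1}\sup W\lesssim K^CQ^{C\delta}.$$
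But $Q\lesssim\sup U_{m-n-1}$. Choosing $\delta$ with $C\delta\le1/2$ gives $\sup U_{m-n-1}\lesssim K^{2C}$. This proves Proposition 5, and with it Theorem 1. ∎

## 7. Continuation

We use a standard consequence of maximality [CG]: *if $V$ is an open subset of a spacelike Cauchy hypersurface of a maximal development $M$, then every development of $V$ embeds in $M$.*

To see this, glue the maximal development $M_V$ of $V$ to $M$ along the domain of dependence $D_M(V)$. Suppose a sequence in $D_M(V)$ converges in $M_V$. Then the causal curves through its points meet $V$ in a fixed compact set, so any limit it has in $M$ lies in $D_M(V)$. The glued space is therefore Hausdorff. It is a development of the Cauchy hypersurface, so it equals $M$.

**Proof of Theorem 2.** Suppose a timelike curve $\gamma\subset\Omega$ has no future endpoint. By (H1) and strong causality, $t\to T$ along $\gamma$.

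For $t_1$ close to $T$, let $\mathcal P$ be the chronological past of $\gamma$ within $\Omega\cap\{t>t_1\}$. Its closure $\overline{\mathcal P}$ in $M$ lies in one flow chart. In that chart $\gamma$ has a limit $y_*$, which corresponds to no point of the chart domain. Since $|y-y_*|\lesssim T-t$ on $\overline{\mathcal P}$, we have $t<T$ there.

*Smooth coordinates near $y_*$.* Let $r$ be small, rescale lengths by $r^{-1}$, and put $q=y_*-\partial_0\in\mathcal P$. Identify $T_qM$ with Minkowski space, with time axis along $X$. Let $O$ be the set of future vectors $v$ of speed less than $1/2$ with $\exp_qv\in\overline{\mathcal P}$.

By Lemma 6, parallel frames along the corresponding geodesics are bounded. By Theorem 1, each rescaled $D^jR$ tends to zero uniformly as $r\to0$. The Jacobi equation and its derivatives then show that $\exp_q^*g\to\eta$ in every $C^j$, uniformly on $O$. They also show that $d\exp_q$ and its inverse are bounded there.

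Fix a small $\rho$, independent of $r$. Put
$$U=\overline{\mathcal P}\cap\{y^0\ge y_*^0-\rho\},\qquad w=y_*-10\rho\,\partial_0 .$$
By Lemma 6, $w=\exp_qv$ for some $v\in O$ whose speed is bounded away from $1/2$. Segments from $w$ to points of $U$ are timelike and lie in $\overline{\mathcal P}$. Their lifts starting at $v$ have length $O(\rho)$, so they remain in $O$.

These lifts define a smooth right inverse $x$ of $\exp_q$ near $U$. It is a coordinate system in which $g\to\eta$ on $U$, in every $C^j$, as $r\to0$. Let $x_*$ be the limit of $x(\gamma)$. Following timelike curves up to $\gamma$ shows that
$$x_*^0-x^0\approx y_*^0-y^0\approx T-t\quad\text{on }U.$$

*A compact piece of data.* Fix $\sigma\ll\rho$. Put $S=\{x^0=x_*^0-\sigma\}$ and $E=S\cap U$. By (H1), $E$ is compact.

The set $E$ is also acausal for small $r$. Indeed, let $E_1=\overline{\mathcal P}\cap\{t=t_1\}$. For small $r$, $U$ misses the compact set $J^+(E_1)\cap J^-(E_1)$. So a causal curve between points of $U$ stays in $U$, where $x^0$ is strictly increasing along it.

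By global hyperbolicity, a small compact neighbourhood $\overline V$ of $E$ in $S$ is acausal too. Take it with smooth boundary. By [BS, Theorem 1.1], it lies in a spacelike Cauchy hypersurface of $M$.

Within $\{x^0>x_*^0-2\sigma\}$, the set $x(U\cap\mathcal P)$ is closed under past-directed motion of speed at most $1/2$. It is therefore the region below a $2$-Lipschitz graph. Stein's extension theorem [St, Ch. VI] and a cutoff give a smooth metric $g_1$ on $\mathbb R^{1+n}$ with these properties:

* it equals $g$ on this region near $S$;
* it equals $\eta$ outside a fixed compact set;
* it tends to $\eta$ in every $C^j$ as $r\to0$.

The difference $g-g_1$ vanishes to infinite order on $E$. Fix a large $j$. Using a cutoff supported close enough to $E$, and shrinking $V$, we can arrange that $g_1=g$ near $\overline V$ while $g_1$ remains $C^j$-close to $\eta$.

*Solving past the endpoint.* Solve the reduced Einstein equations in wave gauge with the data induced by $g_1$ on $S$. For small $r$, Cauchy stability gives a solution close to $\eta$ on a slab of unit height on either side of $S$. The constraints hold on $V$. So the domain of dependence $D'$ of $V$ in this slab is a vacuum development of $V$. It is open and relatively compact in the slab. By the fact above, we may regard $D'$ as a subset of $M$.

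Follow $\gamma$ from $E$ for as long as it stays in $D'$. This portion has an endpoint $p'$ in the slab. Past causal curves from its points meet $S$ only in the compact set $E$. Hence $J^-(p')\cap S\subset E\subset V$, and so $p'\in D'$. Thus $\gamma$ never leaves $D'$, and it has the endpoint $p'\in M$. This is a contradiction. ∎

**Proof of Corollary 3.** Suppose such a point $p$ exists. Take a chart centred at $p$ in which the metric at $p$ is $\eta$. For small $T$, let $X=\partial_0$ and $t=y^0+T$. Let $\Omega$ be the chronological past of the negative $y^0$-axis within $\{t>0\}$.

By the limit curve theorem, the closure of $\Omega\cap\{t\le T'\}$ is a compact subset of $J^-(p,U)\setminus\{p\}\subset M$ for each $T'<T$. So $\Omega$ is a past region. The tensor $\mathcal L_Xg=\partial_0g$ is bounded. By Theorem 2 the axis has an endpoint in $M$. That endpoint must be $p$, a contradiction.

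For the last assertion, suppose $q\in\tilde M\setminus M$ lies, say, to the future of $\Sigma$. Global hyperbolicity for continuous metrics [Sä] provides a time function and makes $J^-(q)\cap J^+(\Sigma)$ compact. A minimum point of the time function on $(J^-(q)\cap J^+(\Sigma))\setminus M$ is a point $p$ of the kind just excluded. ∎

## 8. Proof of Theorem 4

Let $|k|\le b$ and let $X$ be the unit normal. In this section constants may depend on $b$, $t_*$ and the initial slice.

The lapse equation $\Delta N=|k|^2N-1$ gives $b^{-2}\le N\le3/t_*^2$. The spatial metrics have time derivative $-2Nk$, so they are uniformly equivalent. By the De Giorgi–Nash theorem [GT, Theorem 8.24], the functions $N(t,\cdot)$ are uniformly $C^\nu$ for some $\nu\in(0,1)$.

Put $f(t)=1+\|\pi(t)\|_\infty$, so that $f\approx1+\|\nabla N\|_\infty$. We claim that
$$f\le1/\ell\ \text{ on }[t-\ell,t+\ell]\subset(t_0,t_*)\quad\Longrightarrow\quad f(t)\lesssim\ell^{\nu-1}. \tag{19}$$

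Under this hypothesis, each point of the slice at time $t$ is the centre of a relatively compact $\hat g$-ball of radius $c\ell$ on which $|\pi|\le1/\ell$. Chen's theorem [C, Theorem 1.1 and Corollary 1.2] then gives an immersed chart of radius $c'\ell$ about that point. In it, $g$ and $X$ are uniformly close to $\eta$ and $\partial_0$, and are bounded in the scale-invariant norm of $W^{1,8}\subset C^{1/2}$.

The slice is orthogonal to $X$. It is therefore a $C^{1,1/2}$ graph with a $C^{1/2}$ induced metric, with scale-invariant bounds. The interior gradient estimate [GT, Theorem 8.32] gives
$$|\nabla N|\lesssim\ell^{-1}\operatorname{osc}N+\ell\lesssim\ell^{\nu-1}.$$
This proves (19).

Next we show that $f(t)\lesssim(t_*-t)^{-1}$ near $t_*$. Otherwise there is a $t_1$ near $t_*$ with $f(t_1)$ large and $f(t_1)(t_*-t_1)>4$. Apply (19) with $\ell=1/(2f(t_1))$. Its conclusion fails, so there is a $t_2$ with $|t_2-t_1|\le\ell$ and $f(t_2)>2f(t_1)$. Iterating gives times within $1/f(t_1)$ of $t_1$ along which $f\to\infty$. This contradicts smoothness before $t_*$.

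Finally apply (19) with $\ell=c(t_*-t)$. It gives $f(t)\lesssim(t_*-t)^{\nu-1}$, which is integrable. Theorem 1 now bounds the curvature, and Anderson's theorem [A] continues the foliation beyond $t_*$. ∎
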